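# Counterexamples to the Casson invariant conjecture of Neumann and Wahl

Claude

*Autonomous unpublished manuscript*

**Abstract.** Neumann and Wahl conjectured in 1990 that if the link of an isolated complete intersection surface singularity is an integral homology sphere, then its Casson invariant is one eighth of the signature of the Milnor fiber. We disprove this with an explicit singularity in $\mathbb C^4$ that has Casson invariant $-15$ and signature $-104$. We show that the error is unbounded, and that one homology sphere can be the link of complete intersections with arbitrarily many different Milnor numbers. We also disprove their conjecture that such links satisfy the semigroup condition.

## 1. Introduction

Throughout, *ICIS* means isolated complete intersection surface singularity, and *homology sphere* means integral homology 3-sphere. We write $p_g$, $\mu$ and $\sigma$ for the geometric genus, the Milnor number and the signature of the Milnor fiber. The Casson invariant $\lambda$ is normalized by $\lambda(\Sigma(2,3,5))=-1$.

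**Casson Invariant Conjecture** [NW1]. *If the link $\Sigma$ of an ICIS $X$ is a homology sphere, then $\lambda(\Sigma)=\sigma(X)/8$.*

### Previous results

The formula was proved for Brieskorn hypersurfaces by Fintushel and Stern [FS]. It was then proved for Brieskorn complete intersections [NW1, FMS], for hypersurfaces $z^n+f(x,y)=0$ [NW1], and for certain iterated cyclic covers by Collin and Saveliev [CS].

The conjecture led Neumann and Wahl to the singularities of *splice type* [NW2, NW3]. These complete intersections realize every homology sphere link whose splice diagram satisfies the *semigroup condition*. The strongest positive result is due to Némethi and Okuma [NO]: the conjecture holds for all singularities of splice type. Cueto, Popescu-Pampu and Stepanov [CPS] have announced a proof of the finer Milnor Fiber Conjecture for that class.

Luengo-Velasco, Melle-Hernández and Némethi [LMN] disproved the extensions of the conjecture to Gorenstein singularities and to rational homology sphere links. Their examples do not touch the original conjecture. It remained open, together with two companion problems (see [W, §3]):

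* Is every ICIS with homology sphere link of splice type?
* Does its link at least satisfy the semigroup condition? This is Conjecture 1 of [NW3].

### New results

We answer all three questions in the negative.

**Theorem A.** *In $\mathbb C[w,x,y,z]$ put*
$$a=w^2-4y,\qquad e=w^2-y,\qquad g=w^3-3wy-x^2,\qquad d=x^2+2g+w^2x .$$
*Define two germs at the origin of $\mathbb C^4$ by*
$$X:\quad z^2-ad=-wg^2,\qquad ae^2-2exz+dx^2=(w^2+y)g^2+w^3xy^2,$$
$$X':\quad x^2-4y^3=w^{13},\qquad z^2=x^3+w^{11}y^2 .$$
*Both are ICIS, and both have the following resolution graph of rational curves.*

```
 -2   -2   -2   -2   -2   -2   -2
  o----o----o----o----o----o----o
            |         |
            o -2      o -13
```

*Their common link is a homology sphere with $\lambda=-15$, and their invariants are:*

| | $p_g$ | $\mu$ | $\sigma$ |
|---|---|---|---|
| $X$ | 27 | 212 | −104 |
| $X'$ | 29 | 236 | −120 |

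*Thus $X$ violates the Casson Invariant Conjecture and is not of splice type.*

Both $\lambda$ and $\sigma/8$ reduce mod 2 to the Rokhlin invariant, so the discrepancy 2 is the smallest possible. Because $X$ and $X'$ have the same link, no other invariant of the link can replace $\lambda$ in the conjecture.

**Theorem B.** *For $n\ge1$, the link $\Sigma_n$ of the hypersurface singularity*
$$H_n:\quad (x^2-y^5-w^{20n+3})^2=x^7+w^{70n+11}$$
*is a homology sphere. For each $j=0,1,\dots,n$ there is an ICIS $X_{n,j}\subset\mathbb C^4$ with link $\Sigma_n$ and*
$$\sigma(X_{n,j})/8=\lambda(\Sigma_n)+4j,\qquad \mu(X_{n,j})=\mu(H_n)-48j .$$

**Theorem C.** *Infinitely many homology spheres that violate the semigroup condition are links of ICIS in $\mathbb C^4$.*

### The idea

Let $Y\subset\mathbb C^4$ be a non-Gorenstein surface defined by the $2\times2$ minors of
$$\begin{pmatrix}a&z&x\\ z&d&e\end{pmatrix}.$$
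Because the matrix has a symmetric block, the equations $z^2-ad=0$ and $ae^2-2exz+dx^2=0$ define a double structure on $Y$ (Valla [V]; see also [KU]). A high-order perturbation of these two equations behaves like a double cover of $Y$ branched along a curve in $|-2K_Y|$. In this way a complete intersection can inherit an "abnormal" geometric genus from $Y$.

In Theorem A, $Y$ is a version of Laufer's non-Gorenstein singularity with link $\Sigma(2,3,13)$. Deforming a cyclic cover so as to lower its embedding dimension is an idea of Mori [M]. This description is only motivation; the proofs below are direct computations.

### Results used

**(F1)** (Laufer [L], Durfee [D].) Suppose that a good resolution of an ICIS has as exceptional divisor a tree of $b_2$ rational curves, with canonical cycle $K$. Then
$$\mu=12p_g+K^2+b_2,\qquad \sigma=-8p_g-K^2-b_2 .$$

**(F2)** ([NW2, Theorem 7.2], [NW3, Theorem 2.1].) Splice type equations for the splice diagram of a homology sphere, with arbitrary higher weight terms, define an ICIS with the resolution graph of that diagram. Each variable cuts out an irreducible curve whose strict transform meets the corresponding end curve transversally.

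**(F3)** ([NO].) Such an ICIS satisfies $\sigma=8\lambda$. In particular, its geometric genus depends only on the diagram.

The disproof itself, namely that $X$ and $X'$ have the same link and different signatures, needs only (F1).

## 2. Weighted blow-ups

Fix $j\ge1$ and let $S=\mathbb C[s,\rho]$, with $\deg s=1$ and $\deg\rho=j$.

Give the coordinates of $\mathbb C^N$ positive integer weights, and let $X\subset \mathbb C^N$ be an affine scheme through $0$. The *initial form* of a polynomial is its part of lowest weight. The associated graded ring $R=\operatorname{gr}\mathcal O_X$ is the quotient of the polynomial ring by the initial forms of all elements of the ideal of $X$. Since $\dim R=\dim_0X$, we have:

> $(*)$ If $\dim_0X\ge2$ and some of these initial forms define a two-dimensional domain, then that domain is $R$, and $\dim_0X=2$.

Assume that $(X,0)$ is a two-dimensional complete intersection and that the following hold.

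* **(H1)** $R$ is a graded subring of $S$, and $\nu:\mathbb C^2\to\operatorname{Spec}R$ is finite, birational and bijective.
* **(H2)** If $j>1$, then $\nu$ is an isomorphism near the points with $s=0$, $\rho\neq0$.
* **(H3)** $R$ is free over a polynomial subring on two homogeneous generators of degrees $\delta_1,\delta_2$, with a homogeneous basis of degrees $k_1,\dots,k_t$.

Put
$$N(R)=\sum_{i=1}^t\#\{(m_1,m_2)\in\mathbb Z_{>0}^2:\ m_1\delta_1+m_2\delta_2\le k_i\}.$$

If $f=f_0+f_1+\cdots$, where $f_0$ is the initial form and $f_i$ has weight $i$ more than $f_0$, write $f_\tau=\sum\tau^if_i$. As $f$ runs through the ideal of $X$, the $f_\tau$ define $\mathcal X\subset\mathbb C^N\times\mathbb C$. This scheme is flat over the $\tau$-line, with central fiber $\operatorname{Spec}R$. Give $\tau$ weight $-1$. Then
$$\bar X=\big(\mathcal X\setminus(\{0\}\times\mathbb C)\big)/\mathbb C^*$$
is the strict transform of $X$ under the weighted blow-up. Its exceptional curve $C=\operatorname{Proj}R$ is rational and unibranch, by (H1).

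When $j>1$, the point $s=0$ of $C$ is special. There, by (H2), the pair $(\bar X,C)$ is the quotient of $(\mathbb C^2_{s,\tau},\{\tau=0\})$ by the cyclic group of order $j$ acting with weights $(1,-1)$. This is an $A_{j-1}$ singularity.

At every other point of $C$ the stabilizer is trivial. So $\bar X$ is locally a transverse slice of $\mathcal X$, and $C$ is the Cartier divisor $\tau=0$. In particular, $\bar X$ is smooth at such a point if $C$ is.

**Lemma 1.** *Suppose that at each singular point $Q$ of $C$ the germ $(\bar X,Q)$ is normal with homology sphere link, possibly $S^3$. Then:*

1. *$(X,0)$ is an ICIS with homology sphere link.*
2. *A resolution graph of $X$ is determined by $j$ and the embedded resolution graphs of the germs $(C,Q)\subset(\bar X,Q)$.*
3. $p_g(X)=N(R)+\sum_Qp_g(\bar X,Q)$.

Part 3 is a standard formula for filtered blow-ups (compare [TW]). We include its proof.

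*Proof.* Near $C$, the surface $\bar X$ is smooth off $C$. So $(X,0)$ is an isolated singularity, and hence normal.

Resolve the pairs $(\bar X,C)$ at the points $Q$ and at the $A_{j-1}$ point. The exceptional divisor over $0\in X$ is then a tree of rational curves, in which each local graph is attached by one edge to the strict transform $\tilde C$.

The line bundle $\mathcal O(-jC)|_C=\mathcal O_C(j)$ has degree 1, so $C^2=-1/j$. This number and the local graphs determine $\tilde C^2$, which proves 2. The determinant of the whole graph is $-C^2$ times the product of the local determinants. This is $(1/j)\cdot j=1$, which proves 1.

For 3, consider the exact sequences
$$0\to\mathcal O_{\bar X}(n+1)\xrightarrow{\ \tau\ }\mathcal O_{\bar X}(n)\to\mathcal O_C(n)\to0\qquad(n\ge0).$$
Since $R$ is Cohen–Macaulay, $H^0(\mathcal O_C(n))=R_n$. These sections lift to $\mathcal O_{\bar X}(n)$ by the definition of $R$. Moreover, $H^2$ vanishes on $\bar X$, and $H^1(\mathcal O_{\bar X}(n))=0$ for $n\gg0$. Therefore
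$$h^1(\mathcal O_{\bar X})=\sum_{n\ge0}h^1(\mathcal O_C(n))=\sum_{n\ge0}\dim H^2_{\mathfrak m}(R)_n .$$
By (H3), $H^2_{\mathfrak m}(R)$ has a basis with degrees $k_i-m_1\delta_1-m_2\delta_2$, where $m_1,m_2>0$. So the sum is $N(R)$. The Leray sequence for a resolution of $\bar X$ adds the local geometric genera. ∎

## 3. The doubling construction

Let $S_0=\mathbb C[s,\rho^2]\subset S$, and fix an integer $h\ge1$. Grade $P=\mathbb C[w,x,y,z]$ so that $x,y,z$ have weights $3h,4h,5h$ and $w$ has some positive weight. Suppose we are given:

* homogeneous $u,v,p,q\in S_0$ of degrees $h,2h,2h,2h$;
* homogeneous $a,e,d_0\in P$ of weights $4h,4h,6h$;
* a graded homomorphism $\varphi:P\to S_0$ with
$$\varphi\begin{pmatrix}a&z&x\\ z&d_0&e\end{pmatrix}=\begin{pmatrix}u^2p&uvp&uq\\ uvp&v^2p&vq\end{pmatrix}.\tag{1}$$

We require two conditions.

* **(D1)** The monomial $y$ has nonzero coefficient in both $a$ and $e$.
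* **(D2)** $S_0$ is finite of degree 3 over $\varphi(\mathbb C[w,x])$, and $R^+:=\varphi(P)$ has the same fraction field as $S_0$.

Let $m$ be odd, with $\kappa:=mj-7h>0$. Choose $d,\alpha,\beta\in P$ with initial forms $d_0,\alpha_0,\beta_0$, where $\alpha_0$ and $\beta_0$ have weights $2mj-2h$ and $2mj-4h$ and satisfy
$$\varphi(\alpha_0)\,p+\varphi(\beta_0)\,q^2=r^2,\qquad r\in\mathbb C^*\rho^m.\tag{2}$$
Define $X\subset\mathbb C^4$ by
$$z^2-ad=\beta,\qquad ae^2-2exz+dx^2=\alpha.\tag{3}$$
Re-embed $X$ in $\mathbb C^6$ using the additional coordinates
$$\eta=ae-xz,\qquad\zeta=ez-dx,$$
and give these the weights $mj+h$ and $mj+2h$.

**Proposition 2.** *The germ $(X,0)$ is a two-dimensional complete intersection. The map $\varphi$, extended by $\eta\mapsto ur$ and $\zeta\mapsto vr$, induces an isomorphism*
$$\operatorname{gr}\mathcal O_X\cong R:=R^+[ur,vr]\subset S.$$
*The ring $R$ is free over $\mathbb C[w,x]$ with basis $1,y,z,\eta,\zeta,z\eta$. The kernel of $\varphi$ on $P$ is generated by the $2\times2$ minors of the left-hand matrix in (1).*

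*Proof.* Expanding the definitions gives nine identities on $X$:
$$\begin{array}{lll}
ae-xz=\eta, & ez-dx=\zeta, & z^2-ad=\beta,\\[2pt]
e\eta-x\zeta=\alpha, & a\zeta-z\eta=x\beta, & z\zeta-d\eta=e\beta,\\[2pt]
\eta^2=a\alpha+x^2\beta,\quad & \eta\zeta=z\alpha+xe\beta,\quad & \zeta^2=d\alpha+e^2\beta .
\end{array}\tag{4}$$
In the first two rows, the lowest weight on the right exceeds that on the left by $\kappa$ or $2\kappa$. In the last row the two lowest weights are equal. So the initial forms are obtained by deleting the right sides in the first two rows and replacing $d,\alpha,\beta$ by $d_0,\alpha_0,\beta_0$.

Let $G$ be the ring defined by these nine forms. By (1) and (2), $G$ maps onto $R$.

Modulo $(w,x)$, both $a$ and $e$ are nonzero multiples of $y$. Also $d_0\equiv0$, because no monomial in $y,z$ has weight $6h$. Hence in $G/(w,x)$ we have
$$y^2=yz=z^2=y\eta=z\zeta=\eta^2=\eta\zeta=\zeta^2=0,\qquad y\zeta\in\mathbb C\,z\eta .$$
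It follows that $1,y,z,\eta,\zeta,z\eta$ generate $G$ as a $\mathbb C[w,x]$-module.

Since $m$ is odd, (D2) shows that $R$ has the same fraction field as $S$ and has rank 6 over $\mathbb C[w,x]$. So these six elements are a basis, and $G=R$. Now $(*)$ applies.

For the last assertion, the quotient of $P$ by the minors is generated by $1,y,z$ over $\mathbb C[w,x]$. It maps onto $R^+$, which has rank 3, so the two rings are equal. ∎

**Local equations.** Let $Q\in C$ be a point with trivial stabilizer at which $w,a,x$ are nonzero. On the slice $w=1$, homogenizing consequences of (3) and (4) gives
$$xz=ae-\tau^\kappa\eta,\tag{5}$$
$$ae^2-x^2d_\tau=\tau^\kappa(2e\eta-\tau^\kappa\alpha_\tau),\tag{6}$$
$$\eta^2=a\alpha_\tau+x^2\beta_\tau.\tag{7}$$
Here (6) comes from substituting $xz=ae-\eta$ in the second equation of (3). The relation $a\zeta=z\eta+\tau^\kappa x\beta_\tau$ eliminates $\zeta$.

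In each case below, (5)–(7) will define a normal surface germ. That germ contains the two-dimensional germ $(\bar X,Q)$, and therefore equals it.

## 4. Proofs of Theorems A and C

### The first set of data

Take $j=h=1$ and give $w$ weight 2. Let $T$ be an element of degree 2 with $S_0=\mathbb C[s,T]$; we specify it separately for each theorem. Put $\varphi(w)=s^2+2T$, and denote this element also by $w$. Set
$$u=s,\quad v=w-T,\quad q=w+T,\quad p=w+2T,$$
$$\varphi(x)=uq,\quad\varphi(y)=T^2,\quad\varphi(z)=uvp .$$
Let $a,e,g$ be as in Theorem A, and let $d_0=x^2+2g$.

Since $u^2=w-2T$, we have $u^2p=w^2-4T^2$ and $vq=w^2-T^2$, and also
$$u^2q^2=w^3-3wT^2-2T^3,\qquad v^2p=w^3-3wT^2+2T^3 .$$
Thus $\varphi(g)=2T^3$, and (1) and (D1) hold. From $ae^2=(w^3-3wy)^2-4y^3$ we get the polynomial identity
$$ae^2-x^2d_0=g^2-4y^3.\tag{8}$$

The ring $S_0=\mathbb C[s,w]$ is cubic over $\mathbb C[w,x]$, because $2\varphi(x)=3ws-s^3$. The ring $R^+$ contains
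$$T^2,\qquad T^3,\qquad sT^2=\tfrac12\varphi(wx-z),\qquad sT^3=\varphi(xy)-wsT^2 .$$
So $R^+\supset T^2S_0$, and (D2) holds.

Since $v-u^2=T$, the ring $R$ agrees with $\mathbb C[s,\rho^2,\rho^m]$ where $T\neq0$. On $T=0$, the functions $w=s^2$, $x=s^3$ and $ur=sr$ separate points. Hence (H1) holds. Condition (H2) is vacuous, and (H3) is part of Proposition 2.

In both proofs we take $d=d_0+w^2x$.

### Proof of Theorem A

Take $T=\rho^2$ and $m=9$, so that $\kappa=2$. Put
$$\alpha=(w^2+y)g^2+w^3xy^2,\qquad\beta=-wg^2 .$$
The two terms of $\alpha$ have weights 16 and 17. The identity
$$(w^2+T^2)\,p-w\,q^2=2T^3\tag{9}$$
gives (2) with $r^2=8T^9$. Equations (3) are now those of $X$ in Theorem A.

**The local germ for $X$.** The only singular point $Q$ of $C$ is $T=0$, where $(w,x,y,\eta)=(1,1,0,0)$. Eliminate $z$ by (5), and use $g=1-3y-x^2$ as a coordinate in place of $x$. By (8) and the identity $a(1+y)-x^2=g-4y^2$, equations (6) and (7) become
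$$g^2-4y^3=\tau\,(x^3+2\tau e\eta-\tau^3\alpha_\tau),\qquad \eta^2=g^2(g-4y^2)+\tau\,axy^2 .$$
The first equation gives $\tau=(g^2-4y^3)\,U(y,g,\eta)$, with $U(0)=1$. Give $(y,g,\eta)$ the weights $(6,10,15)$. Then
$$(\bar X,Q):\ \ \eta^2=g^3-4y^5+(\text{terms of weight}>30),\qquad C:\ \ g^2=4y^3.\tag{10}$$

**The local germ for $X'$.** Give $(w,y,x,z)$ the weights $(1,4,6,9)$. The initial forms $x^2-4y^3$ and $z^2-x^3$ define the ring
$$R'\cong\mathbb C[s,\rho^4,\rho^6,\rho^9],$$
which is free over $\mathbb C[w,y]$ with basis $1,x,z,xz$. By $(*)$, Section 2 applies.

At the singular point of the exceptional curve, the local equations are $x^2-4y^3=\tau$ and $z^2=x^3+\tau y^2$. After renaming $(x,z)$ as $(g,\eta)$, these again have the form (10).

**The resolution graph.** The surface germ (10) is an $E_8$ singularity, so Lemma 1 applies to both $X$ and $X'$.

Number the exceptional curves of this $E_8$ so that $F_1,\dots,F_7$ form a chain and $F_8$ meets $F_3$. The coordinates $y$ and $g$ have the standard vanishing orders
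$$y:\ (2,4,6,5,4,3,2;\,3),\qquad g:\ (4,7,10,8,6,4,2;\,5).$$
The strict transforms of $y=0$ and $g=0$ meet only $F_7$ and $F_1$, respectively.

So $g^2/y^3$ has orders $(2,2,2,1,0,-1,-2;\,1)$. Its zero and polar divisors are disjoint, and it restricts to a function of degree one on $F_5$. Hence $\tilde C$ meets $F_5$ transversally at one point and meets no other $F_i$. The local equation $g^2-4y^3$ of $C$ vanishes to order 12 along $F_5$, so
$$\tilde C^2=C^2-12=-13 .$$
This is the graph of Theorem A.

The total transform $Z$ of $C$ satisfies $Z\cdot F_i=0$ and $Z\cdot\tilde C=Z^2=-1$. Adjunction gives $K\equiv-11Z$. Therefore $K^2+b_2=-121+9=-112$.

**The invariants.** The $E_8$ singularity is rational, so $p_g=N(R)$.

For $X$, we have $(\delta_1,\delta_2)=(2,3)$ and basis degrees $0,4,5,10,11,15$. Hence
$$p_g(X)=0+0+1+5+7+14=27 .$$
For $X'$, we have $(\delta_1,\delta_2)=(1,4)$ and basis degrees $0,6,9,15$. Hence
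$$p_g(X')=0+2+6+21=29 .$$
Now (F1) gives the stated values of $\mu$ and $\sigma$.

The splice diagram of the graph has two nodes. Their leaf weights are $(3,13)$ and $(2,3)$, and their weights on the connecting edge are $4$ and $59$. The Casson invariant is additive under splicing, so
$$\lambda=\lambda(\Sigma(3,4,13))+\lambda(\Sigma(2,3,59))=-5-10=-15 .$$
The germ $X'$ is of splice type for this diagram, and $\sigma(X')=8\lambda$, as (F3) requires. On the other hand $\sigma(X)/8=-13$. By (F3), $X$ is not of splice type. ∎

### Proof of Theorem C

Let $m\ge9$ be odd, so that $\kappa=m-7\ge2$. Define $T$ by
$$\rho^2=s^2+(2+2/m)\,T=w+2T/m .$$
There are homogeneous $\alpha,\beta\in\mathbb C[w,y]$ with
$$\alpha(w,T^2)\,(w+2T)+\beta(w,T^2)\,(w+T)^2=(w+2T/m)^m.\tag{11}$$
Indeed, the right side is congruent to $w^{m-1}p$ modulo $T^2$. The remaining terms are obtained from $T^2=q^2-wp$ and from (9), by multiplying by polynomials in $w$ and $T^2$.

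Define $X$ by (3). The singular points of $C$ lie among the two points with $T=0$ and the point $\rho=0$. At each of them we use $(y,g,\eta,\tau)$ as ambient coordinates. Equation (6) reads
$$g^2-4y^3=\tau x^3+O(\tau^2).\tag{12}$$

*The two points with $T=0$.* Here $\eta\ne0$, so (7) and (12) can be solved for $\eta$ and $\tau$. Thus $\bar X$ is smooth with coordinates $(y,g)$, and $C$ is the ordinary cusp $g^2=4y^3$.

*The point $\rho=0$.* With $w=1$ we have $T=-m/2$. Then $u^2=1+m$, $p=1-m$ and $q=1-m/2$ are nonzero, and so $a,x,g$ are nonzero.

Also $\beta\neq0$ at this point. Otherwise (11) would force $\alpha=0$ there, and evaluating (11) at $T=+m/2$ would give $0=2^m$.

Solve (12) for $g$; then $\partial g/\partial\tau=x^3/(2g)$ at the point. In (7), the functions $a,\alpha,\beta$ depend only on $y$, and $x^2=1-3y-g$. So the $\tau$-derivative of the right side of (7) is $-\beta x^3/(2g)\ne0$. Thus $\bar X$ is smooth here as well. The curve $C$ has local ring $\mathbb C\{\rho^2,\rho^m\}$.

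By Lemma 1, $X$ is an ICIS with homology sphere link. Its minimal good resolution graph consists of $\tilde C$ joined to the embedded resolution graphs of the plane cusps of types $(2,3)$, $(2,3)$ and $(2,m)$. Each of these three graphs has determinant 1.

The splice diagram therefore has a central node with weights $(1,1,1)$, joined to three nodes with leaf weights $(2,3)$, $(2,3)$ and $(2,m)$. The semigroup condition [NW2, §2] at the central node would require $1\in 2\mathbb Z_{\ge0}+3\mathbb Z_{\ge0}$, which is false. Different values of $m$ give different splice diagrams, and hence different links. ∎

## 5. Proof of Theorem B

### The splice type models

For $n\ge0$ put $k=20n+3$ and $l=70n+11$, so that $2l-7k=1$. Let $\Delta_n$ be the following splice diagram with two nodes.

* The first node has leaf weights $5,k$, and weight $4$ on the connecting edge.
* The second node has leaf weights $2,7$, and weight $5l$ on the connecting edge.

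The weights at each node are pairwise coprime, and the edge determinant is 10. So $\Delta_n$ defines a homology sphere link $\Sigma_n$.

Attach variables $\xi,\tau,\eta,g$ to the leaves of weights $5,k,2,7$. Up to scaling, the two nodes assign to $(\xi,g,\eta,\tau)$ the weights
$$v_1=(2,\ 5,\ 35/2,\ 10/k),\qquad v_2=(2,\ \gamma,\ 7\gamma/2,\ 10/k),$$
where $\gamma=5+5/(7k)$. Note that $5<\gamma<16/3$.

Say that a germ has *type $n$* if it is given by
$$\begin{aligned}c_1g^2+c_2\xi^5+c_3\tau^k&=(\text{terms of $v_1$-weight}>10),\\ c_4\eta^2+c_5g^7+c_6\tau^l&=(\text{terms of $v_2$-weight}>7\gamma),\end{aligned}\tag{13}$$
with all $c_i\ne0$. These are splice type equations for $\Delta_n$. By (F2) and (F3), such a germ is an ICIS with link $\Sigma_n$. Its geometric genus $G_n$ and the embedded resolution graph of $\{\tau=0\}$ depend only on $n$.

The hypersurface $H_n$ has type $n$, as we see by writing it as
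$$g^2-\xi^5-\tau^k=\eta,\qquad \eta^2=g^7+\tau^l .$$
We take $X_{n,0}=H_n$.

Now fix $1\le j\le n$. **From here on, $k$, $l$, $\gamma$, $v_1$ and $v_2$ refer to $\Delta_{n-j}$.**

Consider the germ of type $n$ given by
$$g^2-\xi^5=w^{20n+3},\qquad\eta^2=g^7+w^{70n+11},$$
and give $(w,\xi,g,\eta)$ the weights $(1,4j,10j,35j)$. By $(*)$, its graded ring is $\mathbb C[s,\rho^4,\rho^{10},\rho^{35}]$. This ring is free over $\mathbb C[w,\xi]$ with basis degrees $0,10j,35j,45j$, and (H1)–(H3) hold.

At the singular point of $C$, the local equations are $g^2-\xi^5=\tau^k$ and $\eta^2=g^7+\tau^l$. These have type $n-j$. Lemma 1 gives
$$G_n=(8+136+231)\,j+G_{n-j}=375j+G_{n-j}.\tag{14}$$
We now construct a singularity with the same local type but a different graded ring.

### The second set of data

Take $h=2j$ and $T=\rho^2$. Give $w$ weight 1, let $\varphi(w)=s$, and write $\ell=w^h$. Set
$$u=\ell+T,\quad v=T^2,\quad q=2\ell^2-2\ell T+T^2,\quad p=3\ell^2-6\ell T+5T^2,$$
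$$\varphi(x)=uq,\quad\varphi(y)=T^4,\quad\varphi(z)=uvp .$$
In $P$ define
$$\xi=2\ell^3-x,\qquad g=(z-3\ell^2\xi+\ell y)/5,$$
$$a=3\ell^4-4\ell\xi+5y,\qquad e=2\ell\xi+y,\qquad d_0=5\xi^2-2\ell^2y+4\ell g .$$
Expanding gives $\varphi(\xi)=T^2(\ell-T)$ and $\varphi(g)=T^5$, and then (1) follows. Condition (D1) is clear.

The formula for $\varphi(\xi)$ shows that $S_0$ is cubic over $\mathbb C[w,x]$. The images of $y,g,\xi^2,\xi y$ show that $R^+$ contains $T^4,T^5,T^6,T^7$. Hence $R^+\supset T^4S_0$, and (D2) holds.

The binary forms $p$ and $q^2$ in $(\ell,T)$ are coprime, of degrees 2 and 4. So their ideal contains $T^{11}$. Multiplying by $T^4$, we find homogeneous $\alpha_1,\beta_1\in P$, of weights $13h$ and $11h$, with
$$\varphi(\alpha_1)\,p+\varphi(\beta_1)\,q^2=T^{15}.$$

Take $m=35$, so that $\kappa=21j$. Put
$$d=d_0+w^{6h+k},\qquad\alpha=g^4(\alpha_1+w^kB)+w^{33h+l},\qquad\beta=g^4\beta_1,$$
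where
$$B=b_0\ell^{13}+b_1\ell^{10}\xi+b_2\ell^7\xi^2+b_3\ell^8g$$
and the constants $b_i$ will be chosen below. Condition (2) holds with $r=\rho^{35}$. Let $X_{n,j}$ be defined by (3).

Its graded ring $R$ contains $s$ and agrees with $S$ where $\rho\ne0$. So (H1)–(H3) hold, and the only singular point $Q$ of $C$ is $\rho=0$.

**Lemma 3.** *For suitable constants $b_i$, the germ $(\bar X,Q)$ has type $n-j$, with $C=\{\tau=0\}$.*

*Proof.* Work on the slice $w=1$. The coordinates $\xi,y,g,\eta,\tau$ vanish at $Q$, while $a(Q)=3$ and $x(Q)=2$. For a series in $\xi,g$, "weight" will refer to the weights $(2,5)$. We write $O(\cdots)$ for an element of the ideal with the indicated generators.

The linear part of $ae-xz$ is $5y-10g$. So (5) can be solved as
$$y=y_0(\xi,g)+O(\eta),$$
where $y=y_0$ is the solution of $ae=xz$. Let $\Phi,\Psi,\tilde a\in\mathbb C\{\xi,g\}$ be obtained by substituting $y=y_0$ in
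$$(ae^2-x^2d_0)/x^2,\qquad a\alpha_1+x^2\beta_1,\qquad a .$$

On the surface $ae=xz$, the other two minors of the matrix in (1) are $\pm x\Phi$ and $\pm a\Phi$. By the last assertion of Proposition 2, $\Phi$ is therefore a reduced equation of the plane branch $(\xi,g)=(T^2-T^3,\,T^5)$. Hence
$$\Phi=c\,(g^2-\xi^5)+(\text{weight}>10),\qquad c\neq0 .$$
Dividing (6) by $x^2$ gives
$$\Phi=\tau^k+O(\eta,\,g^4,\,\tau^l).\tag{15}$$
This has the form of the first equation in (13).

On the branch, $\Psi$ restricts to $u^2T^{15}=T^{15}+\cdots$. The $\mathbb C\{\xi\}$-module $T^{16}\mathbb C\{T\}$ is generated by $\xi^8$ and $\xi^6g$. So
$$\Psi=g^3+(\text{weight}\ge16)+A\Phi$$
for some $A\in\mathbb C\{\xi,g\}$ that does not depend on $B$.

The monomials of weight less than 6 are $1,\xi,\xi^2,g$. Since $\tilde a$ is a unit, we can choose the $b_i$ so that $A+\tilde aB$ has weight at least 6. Then
$$\Psi+\tilde aB\Phi=g^3+(\text{weight}\ge16).$$

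Equation (7) is
$$\eta^2=g^4(a\alpha_1+x^2\beta_1+\tau^kaB)+a\tau^l .$$
Use (15) to replace the factor $\tau^k$ inside the parentheses. The equation becomes
$$\eta^2=g^7+3\tau^l+g^4\cdot(\text{weight}\ge16)+O(g^4\eta,\,g^8)+\tau^l\cdot(\text{a non-unit}).$$
The three leading monomials have $v_2$-weight $7\gamma$. Every other term has larger $v_2$-weight; for the first group of error terms this is the inequality $4\gamma+16>7\gamma$. So this is the second equation in (13). ∎

By Lemma 1, $X_{n,j}$ is an ICIS with the same resolution graph as the model used in (14). Its link is therefore $\Sigma_n$.

For its graded ring we have $(\delta_1,\delta_2)=(1,6j)$, and the basis degrees are $0,8j,10j,37j,39j,47j$. Lemma 1 and (14) give
$$p_g(X_{n,j})=(2+4+96+108+161)\,j+G_{n-j}=371j+G_{n-j}=G_n-4j .$$
By (F1),
$$\mu(X_{n,j})=\mu(H_n)-48j,\qquad \sigma(X_{n,j})=\sigma(H_n)+32j .$$
Finally, $\sigma(H_n)=8\lambda(\Sigma_n)$ by (F3). This proves Theorem B. ∎

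## 6. Remaining questions

All our counterexamples have embedding dimension four. We do not know whether the Casson invariant formula holds for all hypersurface singularities with homology sphere link.

In Theorems A and B the difference $\sigma/8-\lambda$ is nonnegative. We do not know whether $\sigma/8\ge\lambda$ holds for every ICIS with homology sphere link.
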